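\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.4in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Prime points via almost orthogonality]{Prime points on hypersurfaces via almost orthogonality}
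\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be an integral form of degree $d$ in $n$ variables. Diao and Yamagishi counted the prime solutions of $F=0$ when $F$ is nonsingular, $d\geq4$ and $n\geq 24d^42^d$. We give a short proof of their theorem, using the Cotlar--Stein lemma and only the classical major arcs. The proof applies to every form of degree $d \geq 2$ whose singular locus has codimension at least $8(d-1)2^d+4$.
\end{abstract}

\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{1}

\tableofcontents

\section{Introduction}

Let $F\in\ZZ[x_1,\ldots,x_n]$ be homogeneous of degree $d\geq2$, with singular locus $V_F^*=\{\x\in\CC^n:\nabla F(\x)=\zero\}$. Writing $\Lambda$ for the von Mangoldt function, we count the zeros of $F$ with prime power coordinates by
$$
N_F(P)=\sum_{\substack{\x\in[1,P]^n\cap\ZZ^n\\ F(\x)=0}}\Lambda(x_1)\cdots\Lambda(x_n).
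$$
Birch~\cite{birch} counted the integer zeros when $\codim V_F^*>(d-1)2^d$, and Diao and Wurzinger~\cite{DW} have recently relaxed this to $\codim V_F^*\geq 2^{d+1}-3$. The first result on $N_F(P)$ for general forms of arbitrary degree is due to Cook and Magyar~\cite{CM}, who needed a codimension of tower type in $d$. Yamagishi~\cite{Y} and then Liu and Zhao~\cite{LZ} brought this down to $4^d$ times a polynomial in $d$. For nonsingular $F$ of degree $d\geq4$, Diao and Yamagishi~\cite{DY} showed that $n\geq24d^42^d$ variables suffice. Our aim is to give a simpler proof of their theorem. The argument needs fewer variables and allows singular forms, so we state the result as follows.

\begin{theorem}\label{t:main}
Let $d\geq2$, and let $F\in\ZZ[x_1,\ldots,x_n]$ be a form of degree $d$ with
\begin{equation}\label{e:hyp}
\codim V_F^*\geq 8(d-1)2^d+4.
\end{equation}
If $F$ has a nonsingular zero in $(0,1)^n$, and one in $(\ZZ_p^\times)^n$ for each prime $p$, then
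$$
N_F(P)\gg P^{n-d}
$$
for all sufficiently large $P$.
\end{theorem}

When $V_F^*=\{\zero\}$ the codimension is $n$, so this contains \cite[Theorem~1.1]{DY}. For quartic forms, for example, $388$ variables replace $98304$. We deduce Theorem~\ref{t:main} from an asymptotic formula, Theorem~\ref{t:asymptotic}, which contains \cite[Theorem~2.1]{DY}.

The proof in~\cite{DY} is built on the mean value estimate \cite[Proposition~5.1]{LZ}. The number of variables which that estimate requires is inversely proportional to the exponent saved in a Weyl sum over primes. A good exponent is obtained in~\cite{DY} from Vinogradov's mean value theorem and estimates for Type~I and Type~II sums. These bounds lose a factor $P^\ve$, so the major arcs have to be enlarged beyond the range of the Siegel--Walfisz theorem. This in turn calls for the major arc analysis of~\cite{Y} and for bounds on complete character sums.

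None of these steps is needed here. We write the exponential sum as a bilinear form in two blocks of variables, with matrix $T_\alpha$. Birch's inequality for Weyl sums over the \emph{integers} shows that $T_\alpha$ and $T_\beta$ are almost orthogonal unless $\alpha-\beta$ is close to a rational with small denominator. By the Cotlar--Stein lemma, integration over $\alpha$ then gains the full factor $P^{-d}$, up to logarithms. It only remains to save a power of $\log P$ on the minor arcs, and for this any positive exponent is enough. We quote three analytic results: Birch's inequality, the Siegel--Walfisz theorem and, only when $F$ is diagonal, Vinogradov's classical bound for $\sum_p e(ap^d/q)$.

\subsection*{Attribution}
The division of the variables into two large blocks and one small block is due to Liu and Zhao~\cite{LZ}, as is the application of Birch's inequality at a difference of two frequencies. The closest precedent for our use of matrices is the work of Wang~\cite{W} on zeros with friable coordinates, which takes high even moments of an operator integrated over the minor arcs and also reaches a codimension of order $d2^d$. Wang uses a trace estimate when the restrictions of $F$ to both blocks have large rank, and a dimension estimate for forms on long cycles otherwise. The shift in Lemma~\ref{l:orth} lets us handle all forms by one sum with four terms in its phase. Lemma~\ref{l:CS} and its proof are standard in harmonic analysis; see \cite{cotlar} and \cite[Chapter~VII]{stein}. The removal of weights in Section~\ref{ss:mixed} is the usual treatment of a bilinear sum. Finally, the device of deducing the convergence of the singular series from the minor arc bound can be found in \cite[Lemma~4.2]{DW}.

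\section{Preliminaries}\label{s:prelim}

From now on $F$ satisfies \eqref{e:hyp}. We number the variables so that $x_n$ occurs in $F$ and, if $F$ is not diagonal, so that $x_n$ occurs in a monomial together with another variable.

Fix continuously differentiable functions $\omega_1,\ldots,\omega_n:[0,1]\to[0,1]$, none identically zero, and put $W(\bt)=\omega_1(t_1)\cdots\omega_n(t_n)$. Let $P$ be a large real number, and set
$$
L=\log P,\qquad \lambda_i(x)=\omega_i(x/P)\Lambda(x),\qquad \varrho=\frac{1}{(d-1)2^{d-1}}.
$$
The coordinates of $\x,\y,\z,\uu$ and the variables $x,w$ are summed over the integers in $[1,P]$ unless another range is given. Implied constants may depend on $F$, on the $\omega_i$ and on fixed exponents such as $A,B,C$. Chebyshev's bound gives
\begin{equation}\label{e:cheb}
\sum_x\lambda_i(x)\ll P\qquad\text{and}\qquad\sum_x\lambda_i(x)^2\ll PL.
\end{equation}
With $e(t)=e^{2\pi it}$, we define
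$$
S(\alpha)=\sum_{\x}\lambda_1(x_1)\cdots\lambda_n(x_n)\,e(\alpha F(\x)).
$$

We describe the arcs by means of the height
$$
H(\alpha)=\min_{q\in\NN,\ a\in\ZZ}\max\bigl(q,\,P^d|q\alpha-a|\bigr),
$$
which is an even function on $\RR/\ZZ$. By Dirichlet's theorem $H(\alpha)\leq P^{d/2}$, and the definition gives
\begin{equation}\label{e:dilate}
|c|^{-1}H(\alpha)\leq H(c\alpha)\leq|c|H(\alpha)\qquad(c\in\ZZ\setminus\{0\}).
\end{equation}
For $Q\geq1$, let $\MM(Q)=\{\alpha\in\RR/\ZZ:H(\alpha)\leq Q\}$, and let $\mm(Q)$ be its complement. For fixed $\eta>0$ we have
\begin{equation}\label{e:measure}
|\MM(Q)|\leq2Q^2P^{-d}\qquad\text{and}\qquad\int_{\mm(Q)}H(\alpha)^{-2-\eta}\,\d\alpha\ll Q^{-\eta}P^{-d}.
\end{equation}
Indeed, each $q\leq Q$ contributes at most $2QP^{-d}$ to the measure, and the second bound follows from the first by dyadic summation.

The asymptotic formula we shall establish is the following.

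\begin{theorem}\label{t:asymptotic}
Let $F\in\ZZ[x_1,\ldots,x_n]$ be a form of degree $d\geq2$ satisfying \eqref{e:hyp}. There is a constant $c(F;W)$ such that, for every $A>0$,
$$
\sum_{\x:\,F(\x)=0}\lambda_1(x_1)\cdots\lambda_n(x_n)=c(F;W)P^{n-d}+O\bigl(P^{n-d}L^{-A}\bigr).
$$
The constant is positive if $F$ has a nonsingular zero $\x_0\in(0,1)^n$ with $W(\x_0)>0$, and a nonsingular zero in $(\ZZ_p^\times)^n$ for each prime $p$.
\end{theorem}

Theorem~\ref{t:main} is the case $\omega_1=\cdots=\omega_n=1$. The smooth count of~\cite{DY} is the case $\omega_i(t)=\omega(t-x_{0,i})$, where $\omega$ is a bump function.

We shall use Birch's inequality in the following form.

\begin{lemma}[Birch]\label{l:birch}
Let $G\in\ZZ[x_1,\ldots,x_k]$ be a form of degree $d$ with $\codim V_G^*\geq r\geq1$. Let $\phi$ be a real polynomial of degree less than $d$, and let $\mathcal B\subseteq[1,P]^k$ be a product of intervals. Then
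$$
\sum_{\x\in\mathcal B\cap\ZZ^k}e\bigl(\alpha G(\x)+\phi(\x)\bigr)\ll_G P^kL^{2k}H(\alpha)^{-r\varrho},
$$
uniformly in $\alpha$, $\phi$ and $\mathcal B$.
\end{lemma}

\begin{proof}
Birch's argument \cite[Sections~2--3]{birch} is recorded with logarithms in place of $P^\ve$ in \cite[Lemma~3.6]{LZ}. For the form $d!\,G$, whose symmetric coefficients are integers, it states that
$$
\sum_{\x}e\bigl(\theta\, d!\,G(\x)+\phi(\x)\bigr)\ll_G P^kL^kQ^{-r\varrho}
$$
uniformly in $\phi$, whenever $Q\leq\frac14P^{d/2}$ and $H(\theta)>Q$. Taking $\theta=\alpha/d!$ and $Q=H(\theta)/4$, and using \eqref{e:dilate}, we obtain the lemma for $\mathcal B=[1,P]^k$, with $L^k$ in place of $L^{2k}$. On the integers, the indicator function of a subinterval of $[1,P]$ equals $\int_0^1D(\xi)e(\xi x)\,\d\xi$, where $D$ is a geometric sum with $\int_0^1|D|\ll L$. Linear phases can be absorbed into $\phi$, so a general box costs a further factor $O(L^k)$.
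\end{proof}

For a complex matrix $U$, we write $U^*$ for its conjugate transpose and $\|U\|$ for its operator norm with respect to the Euclidean norms. Recall that $\|U\|^{2k}=\|(UU^*)^k\|$ for $k\in\NN$, and that $\|U\|^2\leq\sum_{i,j}|U_{ij}|^2$. In particular, if $U$ and $V$ have the same size, then
\begin{equation}\label{e:four}
\|UV^*\|^2\leq\sum_{i,i',j,j'}U_{ij}\,\overline{V_{i'j}}\;\overline{U_{ij'}}\,V_{i'j'}.
\end{equation}

\section{Weyl sums over primes}\label{s:weyl}

Write $\x=(\uu,w)$ with $w=x_n$, and let
$$
\mathcal E_{\uu}(\alpha)=\sum_w\lambda_n(w)\,e(\alpha F(\uu,w)).
$$
All we need from this sum is a logarithmic saving in mean square.

\begin{lemma}\label{l:small}
For every $A>0$ there is $B>0$ such that
$$
\sum_{\uu}|\mathcal E_\uu(\alpha)|^2\ll P^{n+1}L^{-2A}\qquad(\alpha\in\mm(L^B)).
$$
\end{lemma}

The proof depends on whether $F$ is diagonal.

\subsection{The diagonal case}
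Here $|\mathcal E_\uu(\alpha)|=|\sum_w\lambda_n(w)e(c\alpha w^d)|$, where $c\neq0$ is the coefficient of $x_n^d$. This is the sum which occurs in the Waring--Goldbach problem. Vinogradov's estimate \cite[Theorem~10]{hua} provides $\sigma=\sigma(d,A)>0$ such that
\begin{equation}\label{e:vin}
\sum_{p\leq X}e(ap^d/q)\ll X(\log X)^{-A-1}
\end{equation}
whenever $\gcd(a,q)=1$ and $(\log X)^\sigma<q\leq X^d(\log X)^{-\sigma}$.

Put $B=\sigma+d(A+1)+1$ and $Q=L^{B-1}$. Dirichlet's theorem gives coprime $a,q$ with $1\leq q\leq P^d/Q$ and $|qc\alpha-a|\leq QP^{-d}$. As $H(c\alpha)>Q$ by \eqref{e:dilate}, we must have $q>Q$, and hence $|c\alpha-a/q|\leq P^{-d}$. The estimate \eqref{e:vin} now applies for $PL^{-A-1}\leq X\leq P$. Using the trivial bound for smaller $X$, we see that its left side is $O(PL^{-A-1})$ for all $X\leq P$. The function
$$
t\mapsto\omega_n(t/P)(\log t)\,e\bigl((c\alpha-a/q)t^d\bigr)
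$$
has supremum and total variation $O(L)$ on $[1,P]$, and the higher prime powers contribute $O(P^{1/2}L)$. Partial summation therefore gives $\mathcal E_\uu(\alpha)\ll PL^{-A}$ for every $\uu$. \qed

\subsection{The non-diagonal case}\label{ss:mixed}
Let $U$ be the matrix with rows indexed by $\uu$, columns indexed by $w$, and entries $e(\alpha F(\uu,w))$. By \eqref{e:four},
$$
\|U\|^4\leq\sum_{\uu',w'}\sum_{\uu,w}e\bigl(\alpha(F(\uu,w)-F(\uu',w)-F(\uu,w')+F(\uu',w'))\bigr).
$$
For fixed $(\uu',w')$, the part of the phase of degree $d$ in $(\uu,w)$ is $\alpha$ times
$$
F(\uu,w)-F(\zero,w)-F(\uu,0).
$$
By our choice of $x_n$ this form is nonzero, so its singular locus has codimension at least $1$. Lemma~\ref{l:birch} gives $\|U\|^4\ll P^{2n}L^{2n}H(\alpha)^{-\varrho}$. Hence, by \eqref{e:cheb},
$$
\sum_\uu|\mathcal E_\uu(\alpha)|^2\leq\|U\|^2\sum_w\lambda_n(w)^2\ll P^{n+1}L^{n+1}H(\alpha)^{-\varrho/2},
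$$
and we may take $B=2(2A+n+1)/\varrho$. \qed

\section{The minor arcs}\label{s:minor}

The goal of this section is the following bound.

\begin{theorem}\label{t:minor}
For every $A>0$ there is $B>0$ such that
$$
\int_{\mm(L^B)}|S(\alpha)|\,\d\alpha\ll P^{n-d}L^{-A}.
$$
\end{theorem}

We start with the integral form of the Cotlar--Stein lemma.

\begin{lemma}\label{l:CS}
Let $\mathfrak a\subseteq\RR/\ZZ$ be measurable, and let $(T_\alpha)_{\alpha\in\mathfrak a}$ be a bounded measurable family of matrices of the same size. Suppose that $K:\RR/\ZZ\to[0,\infty)$ is integrable and
$$
\max\bigl(\|T_\alpha T_\beta^*\|,\|T_\alpha^*T_\beta\|\bigr)\leq K(\alpha-\beta)^2\qquad(\alpha,\beta\in\mathfrak a).
$$
Then $T=\int_{\mathfrak a}T_\alpha\,\d\alpha$ satisfies $\|T\|\leq\int_{\RR/\ZZ}K(\gamma)\,\d\gamma$.
\end{lemma}

\begin{proof}
Let $M=\sup_\alpha\|T_\alpha\|$ and $k\in\NN$. The matrix $(TT^*)^k$ is the integral over $\mathfrak a^{2k}$ of
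$$
\Pi=T_{\alpha_1}T_{\alpha_2}^*\cdots T_{\alpha_{2k-1}}T_{\alpha_{2k}}^*.
$$
We may group the factors into consecutive pairs, starting from either the first or the second factor. This gives
$$
\|\Pi\|\leq\prod_{j\text{ odd}}K(\alpha_j-\alpha_{j+1})^2\qquad\text{and}\qquad\|\Pi\|\leq M^2\prod_{j\text{ even}}K(\alpha_j-\alpha_{j+1})^2,
$$
where $1\leq j<2k$. The geometric mean of these bounds is $M\prod_{j}K(\alpha_j-\alpha_{j+1})$. Integrating over $\alpha_1,\ldots,\alpha_{2k}$ in this order, we obtain
$$
\|T\|^{2k}=\|(TT^*)^k\|\leq M\Bigl(\int_{\RR/\ZZ}K(\gamma)\,\d\gamma\Bigr)^{2k-1}.
$$
Now take $2k$-th roots and let $k\to\infty$.
\end{proof}

Next we divide $\uu$ into two blocks. Put $G(\uu)=F(\uu,0)$ and $R=8/\varrho+1$, so that \eqref{e:hyp} reads $\codim V_F^*\geq2R+2$.

\begin{lemma}\label{l:split}
We can write $\uu=(\y,\z)$ in such a way that $\{\nabla_\y G=\zero\}$ and $\{\nabla_\z G=\zero\}$ both have codimension at least $R$ in $\CC^{n-1}$.
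\end{lemma}

\begin{proof}
If $X$ and $Y$ are cut out by forms of positive degree, then all their components contain the origin, so the affine dimension theorem gives
\begin{equation}\label{e:subadd}
\codim(X\cap Y)\leq\codim X+\codim Y.
\end{equation}
If $\uu\in V_G^*$ and $\frac{\partial F}{\partial x_n}(\uu,0)=0$, then $(\uu,0)\in V_F^*$. Thus $\dim V_G^*-1\leq\dim V_F^*$, and $V_G^*$ has codimension at least $2R$ in $\CC^{n-1}$.

Impose the equations $\partial G/\partial x_i=0$ one at a time, for $i=1,\ldots,n-1$. Each raises the codimension by at most $1$, so after some number $m$ of steps it equals $R$. Let $\y=(x_1,\ldots,x_m)$ and $\z=(x_{m+1},\ldots,x_{n-1})$. By \eqref{e:subadd}, the set $\{\nabla_\z G=\zero\}$ has codimension at least $2R-R=R$.
\end{proof}

Let $T_\alpha$ be the matrix with rows indexed by $\y$, columns indexed by $\z$, and entries
$$
T_\alpha(\y,\z)=P^{-\frac{n+1}{2}}\mathcal E_{(\y,\z)}(\alpha).
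$$
The next lemma is the key step of the proof.

\begin{lemma}\label{l:orth}
For all $\alpha,\beta\in\RR/\ZZ$ we have
$$
\max\bigl(\|T_\alpha T_\beta^*\|,\|T_\alpha^*T_\beta\|\bigr)\ll L^{n}H(\alpha-\beta)^{-4-\varrho/2}.
$$
\end{lemma}

\begin{proof}
Let $U_{\alpha,w}$ be the matrix with entries $e(\alpha F(\y,\z,w))$, so that $T_\alpha=P^{-(n+1)/2}\sum_w\lambda_n(w)U_{\alpha,w}$. The triangle inequality and \eqref{e:cheb} give
\begin{equation}\label{e:triangle}
\|T_\alpha T_\beta^*\|\ll P^{1-n}\max_{w,w'}\|U_{\alpha,w}U_{\beta,w'}^*\|.
\end{equation}
By \eqref{e:four}, we have $\|U_{\alpha,w}U_{\beta,w'}^*\|^2\leq\sum_{\y,\y',\z,\z'}e(\Phi)$, where
$$
\Phi=\alpha F(\y,\z,w)-\beta F(\y',\z,w')-\alpha F(\y,\z',w)+\beta F(\y',\z',w').
$$
Substitute $\y'=\y+\h$, and fix one of the $O(P^{n-1})$ possible values of $(\h,\z')$. Then $(\y,\z)$ runs over a box inside $[1,P]^{n-1}$, and the part of $\Phi$ of degree $d$ in $(\y,\z)$ is
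$$
(\alpha-\beta)\bigl(G(\y,\z)-G(\y,\zero)\bigr).
$$
The form $G(\y,\z)-G(\y,\zero)$ has the same $\z$-derivatives as $G$. Its singular locus therefore lies in $\{\nabla_\z G=\zero\}$ and has codimension at least $R$. Since $R\varrho=8+\varrho$, Lemma~\ref{l:birch} yields
$$
\|U_{\alpha,w}U_{\beta,w'}^*\|^2\ll P^{2(n-1)}L^{2n}H(\alpha-\beta)^{-8-\varrho}.
$$
Together with \eqref{e:triangle}, this proves the bound for $T_\alpha T_\beta^*$. Transposing the matrices interchanges $\y$ and $\z$. As Lemma~\ref{l:split} is symmetric in the two blocks, the same argument bounds $T_\alpha^*T_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:minor}]
Put $Q=L^{4(A+2n)/\varrho}$. By Lemma~\ref{l:small} there is $B>0$ such that, for $\alpha\in\mm(L^B)$,
$$
\|T_\alpha\|^2\leq P^{-n-1}\sum_\uu|\mathcal E_\uu(\alpha)|^2\ll Q^{-6}.
$$
Hence $\|T_\alpha T_\beta^*\|$ and $\|T_\alpha^*T_\beta\|$ are $O(Q^{-6})$ for $\alpha,\beta\in\mm(L^B)$. Combining this with Lemma~\ref{l:orth}, we see that the hypothesis of Lemma~\ref{l:CS} holds on $\mathfrak a=\mm(L^B)$ with
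$$
K(\gamma)=C_0L^n\min\bigl(Q^{-3},H(\gamma)^{-2-\varrho/4}\bigr),
$$
for a suitable constant $C_0$. We use the first entry of the minimum on $\MM(Q)$ and the second on $\mm(Q)$. Then \eqref{e:measure} gives
$$
\int_{\RR/\ZZ}K(\gamma)\,\d\gamma\ll P^{-d}L^n\bigl(Q^{-1}+Q^{-\varrho/4}\bigr)\ll P^{-d}L^{-A-n}.
$$

Choose a measurable function $\zeta$ with $|\zeta(\alpha)|=1$ and $\zeta(\alpha)S(\alpha)=|S(\alpha)|$. The matrices $\zeta(\alpha)T_\alpha$ satisfy the same hypothesis, so $T=\int_{\mathfrak a}\zeta(\alpha)T_\alpha\,\d\alpha$ has norm $O(P^{-d}L^{-A-n})$. Write $\lambda(\y)$ and $\lambda(\z)$ for the products of the weights $\lambda_i(x_i)$ over the two blocks. By \eqref{e:cheb}, we conclude that
\begin{align*}
\int_{\mathfrak a}|S(\alpha)|\,\d\alpha
&=P^{\frac{n+1}2}\sum_{\y,\z}\lambda(\y)\,T(\y,\z)\,\lambda(\z)\\
&\ll P^{\frac{n+1}2}(PL)^{\frac{n-1}2}\|T\|\ll P^{n-d}L^{-A}.\qedhere
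\end{align*}
\end{proof}

\section{The major arcs}\label{s:major}

For $\gcd(a,q)=1$ and $\beta\in\RR$, define
$$
S_{q,a}=\frac1{\varphi(q)^n}\sum_{\h\in((\ZZ/q\ZZ)^\times)^n}e\Bigl(\frac{aF(\h)}q\Bigr),\qquad I(\beta)=\int_{[0,1]^n}W(\bt)e(\beta F(\bt))\,\d\bt.
$$
A star will indicate a sum over the reduced residues $a$ modulo $q$.

\begin{lemma}\label{l:approx}
Let $B,C>0$. If $\gcd(a,q)=1$ and $q,|\beta|\leq2L^B$, then
$$
S(a/q+\beta P^{-d})=P^nS_{q,a}I(\beta)+O(P^nL^{-C}).
$$
\end{lemma}

\begin{proof}
Let $\delta_h=1/\varphi(q)$ if $\gcd(h,q)=1$, and $\delta_h=0$ otherwise. For any $C'>0$, the Siegel--Walfisz theorem \cite[Section~22]{davenport} gives
$$
\sum_{\substack{x\leq X\\x\equiv h\bmod q}}\Lambda(x)=\delta_hX+O(PL^{-C'})\qquad(0\leq X\leq P).
$$
By partial summation, every continuously differentiable $f$ on $[0,1]$ satisfies
$$
\sum_{x\equiv h\bmod q}\Lambda(x)f(x/P)=\delta_hP\int_0^1f(t)\,\d t+O\bigl(PL^{-C'}\sup(|f|+|f'|)\bigr).
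$$
Sort the terms of $S(a/q+\beta P^{-d})$ by the class of $\x$ modulo $q$. In each class, apply the last formula in one coordinate after another to $W(\bt)e(\beta F(\bt))$, whose first partial derivatives are $O(L^B)$. This produces the stated main term with a total error $O(q^nP^nL^{B-C'})$. It suffices to take $C'=C+(n+1)B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:asymptotic}]
Fix $A>0$, take $B$ from Theorem~\ref{t:minor}, and put $Q=L^B$. For $1\leq Y\leq2Q$ and large $P$, the set $\MM(Y)$ is the disjoint union of the arcs $\{a/q+\beta P^{-d}:|\beta|\leq Y/q\}$, where $q\leq Y$ and $a$ is a reduced residue modulo $q$. By \eqref{e:measure} and Lemma~\ref{l:approx} with $C=A+2B$, we have
\begin{align}
P^{d-n}\int_{\MM(Y)}S(\alpha)\,\d\alpha&=\sum_{q\leq Y}\sideset{}{^*}\sum_a\int_{|\beta|\leq Y/q}S_{q,a}I(\beta)\,\d\beta+O(L^{-A}),\label{e:major}\\
P^{d-n}\int_{\MM(Y)}|S(\alpha)|\,\d\alpha&=\Sigma(Y)+O(L^{-A}),\label{e:majorabs}
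\end{align}
where
$$
\Sigma(Y)=\sum_{q\leq Y}\sideset{}{^*}\sum_a\int_{|\beta|\leq Y/q}|S_{q,a}I(\beta)|\,\d\beta.
$$

Since $\MM(2Q)\setminus\MM(Q)\subseteq\mm(Q)$, Theorem~\ref{t:minor} and \eqref{e:majorabs} give
$$
\Sigma(2Q)-\Sigma(Q)\ll L^{-A}=Q^{-A/B}.
$$
The function $\Sigma$ does not depend on $P$, and every large real number $Q$ equals $(\log P)^B$ for some large $P$. The last bound therefore holds for all large $Q$. Summing it over $Q,2Q,4Q,\ldots$ shows that the increasing function $\Sigma$ has a finite limit, with
\begin{equation}\label{e:tail}
\Sigma(\infty)-\Sigma(Q)\ll Q^{-A/B}.
\end{equation}
By monotone convergence, $\Sigma(\infty)$ is the product of $\sum_q\sum_a^*|S_{q,a}|$ and $\int_\RR|I(\beta)|\,\d\beta$. Neither factor vanishes, because $S_{1,0}=1$ and $I$ is continuous with $I(0)>0$. Hence
$$
\mathfrak S=\sum_{q=1}^\infty\sideset{}{^*}\sum_aS_{q,a}\qquad\text{and}\qquad\mathfrak J=\int_\RR I(\beta)\,\d\beta
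$$
both converge absolutely. By \eqref{e:tail}, the right side of \eqref{e:major} at $Y=Q$ equals $\mathfrak S\mathfrak J+O(L^{-A})$. Adding the minor arcs, we obtain
$$
\sum_{\x:\,F(\x)=0}\lambda_1(x_1)\cdots\lambda_n(x_n)=\int_{\RR/\ZZ}S(\alpha)\,\d\alpha=\mathfrak S\mathfrak JP^{n-d}+O(P^{n-d}L^{-A}).
$$
This is the asymptotic formula, with $c(F;W)=\mathfrak S\mathfrak J$.

Now assume the local conditions. The function $q\mapsto\sum_a^*S_{q,a}$ is multiplicative by the Chinese remainder theorem. Thus $\mathfrak S=\prod_p\sigma_p$, where $\sum_p|\sigma_p-1|<\infty$ and, by orthogonality,
$$
\sigma_p=\lim_{k\to\infty}\frac{p^k}{\varphi(p^k)^n}\,\#\bigl\{\h\in((\ZZ/p^k\ZZ)^\times)^n:F(\h)\equiv0\bmod p^k\bigr\}.
$$
By Hensel's lemma, a nonsingular zero in $(\ZZ_p^\times)^n$ gives $\gg_p p^{k(n-1)}$ such $\h$. So every $\sigma_p$ is positive, and $\mathfrak S>0$.

Finally, for $\ve>0$, Fourier inversion gives
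$$
\int_\RR I(\beta)\Bigl(\frac{\sin\pi\ve\beta}{\pi\ve\beta}\Bigr)^2\d\beta=\frac1\ve\int_{[0,1]^n}W(\bt)\max\Bigl(0,1-\frac{|F(\bt)|}\ve\Bigr)\d\bt.
$$
The left side tends to $\mathfrak J$ as $\ve\to0$, by dominated convergence. On a small neighbourhood of $\x_0$ we have $W\gg1$, and $F$ can be taken as one of a system of local coordinates. The part of this neighbourhood where $|F|\leq\ve/2$ therefore has measure $\gg\ve$. Hence the right side is $\gg1$ for small $\ve$, and $\mathfrak J>0$.
\end{proof}

\end{document}
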